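# Counting non-negative integer matrices with prescribed margins at all densities and aspect ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with an error of optimal order, for the number of $m\times n$ non-negative integer matrices with given row and column sums. It contains the smooth margins of Barvinok and Hartigan and places no restriction on the density or on $m/n$. The method also proves the Canfield–McKay conjecture on constant margins for all sufficiently large $m+n$. A separate argument extends the Barvinok–Hartigan formula past the phase transition of the typical matrix.

## 1. Introduction and main results

Let $R=(r_1,\dots,r_m)$ and $C=(c_1,\dots,c_n)$ be positive integer vectors with common sum $N$ and largest entries $r_+$ and $c_+$. We write $\#(R,C)$ for the number of non-negative integer matrices with row sums $R$ and column sums $C$.

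Greenhill and McKay [GM08] found the asymptotics of $\#(R,C)$ when $r_+c_+=o(N^{2/3})$. Canfield and McKay [CM10] treated constant margins when $m/n$, $n/m$ and $mn/N$ are at most a small multiple of $\ln n$. Barvinok and Hartigan [BH12] treated dense smooth margins with $m\asymp n$. Intermediate densities have been reached for near-regular 0-1 matrices [LW23] and for graphs [IM25], and Poisson-weighted tables are treated in [D+26]. For $\#(R,C)$ we know of no formula at intermediate densities, even for constant margins.

### (1.1) The typical matrix and moderate margins

Put $g(x)=(x+1)\ln(x+1)-x\ln x$. The *typical matrix* $Z=(\zeta_{jk})$ maximizes $g(Z)=\sum g(\zeta_{jk})$ over non-negative real matrices with margins $(R,C)$. Its entries are positive, and Lagrange multipliers give $x_j,y_k>0$ with
$$\frac{\zeta_{jk}}{1+\zeta_{jk}}=x_jy_k. \tag{1.1.1}$$
We write $\xi_{jk}=\zeta_{jk}+\zeta_{jk}^2$.

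Fix $0<\delta<1$. The *smooth* margins of [BH12] satisfy three conditions:
$$\delta\le m/n\le 1/\delta,\qquad \delta\tau\le\zeta_{jk}\le\tau,\qquad \tau\ge\delta. \tag{1.1.2}$$
The error obtained there is $(m+n)^{-1/\gamma(\delta)}$ for an unspecified $\gamma(\delta)>0$. We drop the first and third conditions and weaken the second. Call the margins *$\delta$-moderate* if
$$1+\zeta_{jk}\ \ge\ \delta\,(1+\zeta_{j'k'})\quad\text{for all } j,k,j',k'.$$

All margins with $r_+c_+\le(1-\delta)N$ are $\delta$-moderate, however irregular they are. Indeed, if $x_1$ and $y_1$ are the largest multipliers, then $N\le (r_1/x_1)\sum_j x_j$ and $c_1\ge y_1\sum_j x_j$. Hence $x_1y_1\le r_1c_1/N\le1-\delta$, and all $1+\zeta_{jk}\le1/\delta$.

### (1.2) The quantities in the formula

Let $h_r$ be the complete homogeneous symmetric polynomial of degree $r$. Define
$$S_R=\min_{y\in\mathbb R^n_{>0}}y^{-C}\prod_{j}h_{r_j}(y),\qquad S_C=\min_{x\in\mathbb R^m_{>0}}x^{-R}\prod_{k}h_{c_k}(x).$$
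Both problems are convex in logarithmic coordinates.

Let $y$ attain the first minimum. Give each matrix with row sums $R$ a probability proportional to $y^{C'}$, where $C'$ is its vector of column sums. The rows are then independent and $\mathbf E\,C'=C$. Let $\Sigma$ be the covariance matrix of the first $n-1$ column sums, and let $b_k=\sum_j\xi_{jk}$.

**(1.3) Theorem.** *For every $0<\delta<1$ there is $\gamma=\gamma(\delta)$ such that all $\delta$-moderate margins with $r_+,c_+\le N/\gamma$ satisfy*
$$\#(R,C)=\frac{S_R\,S_C}{e^{g(Z)}}\,\sqrt{\frac{2\pi\, b_1\cdots b_n}{\det\Sigma}}\ \ e^{\theta},\qquad\text{where}\quad |\theta|\le\gamma\,\frac{r_+}{N}.$$

We may transpose so that $r_+\le c_+$. Under the middle condition of (1.1.2) alone, the error is therefore $O(1/(m+n))$ as soon as $m$ and $n$ exceed a constant.

### (1.4) Constant margins

Suppose that all $r_j=r$ and all $c_k=c$. Put $\zeta=N/mn$, $\xi=\zeta+\zeta^2$, $\varphi(n)=\frac{n-1}2\ln\left(1+\frac1n\right)$ and
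$$G=\binom{n+r-1}{r}^m\binom{m+c-1}{c}^n\Big/\binom{mn+N-1}{N}.$$
Define $\Delta$ by
$$\#(R,C)=G\exp\left\{\varphi(m)+\varphi(n)-\frac12+\frac{\Delta}{m+n}\right\}.$$
Canfield and McKay conjectured that $0<\Delta<2$ always [CM10, Conjecture 1]. This was known for $m=n\le9$, for several thousand small cases, and for large $m,n$ with $rc=o((mn)^{1/5})$; see [CM10], [GM08]. Let
$$\Delta_n=\frac{67n^3+165n^2+104n-12+2(n^2-1)(5n+6)/\xi}{12\,n(n+2)^2(n+3)}.$$

**(1.5) Theorem.** *As $m\to\infty$, uniformly over $1\le n\le m$ and over all densities,*
$$\Delta=(1+o(1))\left(1+\frac nm\right)\Delta_n .$$
*Moreover, $0<\Delta_n<5/6$. Hence the Canfield–McKay conjecture holds for all but finitely many pairs $(m,n)$.*

For constant margins, the main term of Theorem 1.3 is $G\exp\{\varphi(n)+O(1/mn+1/N)\}$. If $\zeta\ge1$ and $m\ge n\to\infty$, Theorem 1.5 gives $\theta\sim-3/(4m)$. So the order of the error in Theorem 1.3 cannot be improved.

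### (1.6) Margins beyond the phase transition

Let $Q$ be the matrix of the quadratic form $\sum\xi_{jk}(s_j+t_k)^2$ on the hyperplane $t_n=0$. Take the centered Gaussian measure with covariance $Q^{-1}$ and put
$$f_3=\frac16\sum\xi_{jk}(1+2\zeta_{jk})(s_j+t_k)^3,\qquad f_4=\frac1{24}\sum\xi_{jk}(1+6\xi_{jk})(s_j+t_k)^4,$$
$$\mu=\mathbf Ef_3^2,\qquad \nu=\mathbf Ef_4,\qquad \epsilon_{jk}=\xi_{jk}\,\mathbf E(s_j+t_k)^2 .$$
Thus $\epsilon_{jk}/\xi_{jk}$ is the effective resistance between $j$ and $k$ in the network with conductances $\xi_{jk}$.

**(1.7) Theorem.** *Fix $\delta>0$. Along any sequence of margins with all $\zeta_{jk}\ge\delta$, $\sum\epsilon_{jk}^2\le1/\delta$ and $\max\epsilon_{jk}\to0$, we have*
$$\#(R,C)=(1+o(1))\,\frac{e^{g(Z)}}{\sqrt{\det(2\pi Q)}}\,e^{-\mu/2+\nu}.$$

This is the formula of [BH12]. Smooth margins have $\epsilon_{jk}=O(1/n)$, but now the entries of $Z$ need not be comparable.

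For example, fix $A>0$ and $B>1$. Let $R=C$ have $n$ entries $\lfloor An\rfloor$ and $p\le n$ entries $\lfloor ABn\rfloor$, where $p\to\infty$. For $p=\lfloor n^{a}\rfloor$ with $0<a<1$, the $p\times p$ corner of $Z$ blows up when $B>1+\sqrt{1+1/A}$; see [DLP20], [LP22]. Precise asymptotics in that phase were left open in [Wu20].

Theorem 1.7 applies for every $B$. The entries of $Z$ are bounded below by [BH12, Lemma 8.2]. Those outside the corner are bounded above, since each is repeated $n$ times in a row or column. Rayleigh's monotonicity principle then gives $\epsilon_{jk}\le2/p$ in the corner and $\epsilon_{jk}=O(1/n)$ elsewhere.

### (1.8) What remains open

We expect the formula of Theorem 1.3 to hold for all margins, with $\theta=O(\max\xi_{jk}/b_k)$. We have not proved this. In particular, we do not treat the case where a single entry of $Z$ dominates its row and column. The threshold in Theorem 1.5 is not computed.

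## 2. An integral representation and the plan of the proof

Constants implied by $O$, $\Omega$ and $\asymp$ depend only on $\delta$ unless stated otherwise. So does $\gamma$, a large constant whose value may change between occurrences. Let $K=2/\delta$, and put
$$X=\sum_j x_j,\qquad Y=\sum_k y_k,\qquad \Lambda=XY.$$

**(2.1) Lemma.** *Let the margins be $\delta$-moderate, with $r_+/N$ and $c_+/N$ small enough in terms of $\delta$ and a given $T$. Then one can choose the multipliers in (1.1.1) and a number $L\ge2$ so that*
$$1/L\ \le\ 1-x_j,\ 1-y_k\ \le\ K/L\quad\text{for all } j,k, \tag{2.1.1}$$
*and also $X,Y\ge T$ and $1/X\le\gamma(\delta,T)\,r_+/N$.*

*Proof.* Let $q=\max x_jy_k$ and $L=\max\{2,(1-\sqrt q)^{-1}\}$. Scale the multipliers so that $\max x_j=\max\{\sqrt q,\varepsilon_0\}$, where $\varepsilon_0\le1/2$ is small. The lower bounds in (2.1.1) hold. The upper bounds are trivial if $L=2$. Otherwise they follow from $1-x_jy_k\le(1-q)/\delta\le K/L$.

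Thus $\zeta_{jk}\asymp Lx_jy_k$, which gives $X\asymp N\max x_j/r_+$ and $Y\asymp N\max y_k/c_+$. This proves the claims on $X$, and the claim on $Y$ if $\sqrt q\ge\varepsilon_0$. If $\sqrt q<\varepsilon_0$, then $L=2$ and $1\le r_+=O(\varepsilon_0Y)$. So $Y\ge T$ for small $\varepsilon_0$. ∎

In Sections 2–6 we assume only (2.1.1) and that $X,Y$ exceed a large constant. Note that $x_j<1/2$ forces $L\le2K$.

### (2.2) Power sums

For complex sequences indexed by $\ell\ge1$, write
$$\langle a,b\rangle=\sum_\ell \frac{a_\ell b_\ell}{\ell},\qquad |a|^2=\langle a,\bar a\rangle,\qquad a(x)=\sum_\ell\frac{a_\ell x^\ell}{\ell}.$$
Sequences are multiplied coordinatewise. For angles $s=(s_j)$ and $t=(t_k)$ define
$$v_\ell=\frac1X\sum_jx_j^\ell,\qquad V_\ell=\frac1X\sum_jx_j^\ell(e^{i\ell s_j}-1),$$
$$u_\ell=\frac1Y\sum_ky_k^\ell,\qquad U_\ell=\frac1Y\sum_ky_k^\ell(e^{i\ell t_k}-1).$$
Apply Cauchy's formula to $\prod(1-x_jy_k)^{-1}$, as in [BH12, Corollary 2.2]. With the normalized Haar measure on the torus,
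$$\#(R,C)=e^{g(Z)}\int F\,ds\,dt,\qquad F=e^{\Lambda(\langle u,V\rangle+\langle v,U\rangle+\langle U,V\rangle)-iR\cdot s-iC\cdot t}. \tag{2.2.1}$$

Call $\ell$ *short* if $\ell\le\lceil L/2K\rceil$, and *long* otherwise. For short $\ell$, the numbers $x_j^{\ell-1},y_k^{\ell-1},u_\ell,v_\ell$ lie in $[1/2,1]$. For $|\theta|\le\pi$, elementary estimates give
$$\omega(\theta):=\sum_{\ell\text{ short}}\frac{1-\cos\ell\theta}{\ell}\ \asymp\ \ln(1+L^2\theta^2)\ \asymp\ \sum_{\ell\ge1}\Big(1-\frac1L\Big)^{\ell-1}\frac{1-\cos\ell\theta}{\ell}. \tag{2.2.2}$$
Also $\omega(\theta+\theta')\le2\omega(\theta)+2\omega(\theta')$. We put
$$\mathcal E=\mathcal E(s,t)=\sum_j\frac{x_j}X\,\omega(s_j)+\sum_k\frac{y_k}Y\,\omega(t_k).$$

Define
$$P_R(a)=\int e^{\Lambda\langle u+a,V\rangle-iR\cdot s}\,ds=\prod_jP_j(a),$$
where
$$P_j(a)=\frac1{2\pi}\int_{-\pi}^\pi \exp\Big\{Y\big[(u+a)(x_je^{i\theta})-(u+a)(x_j)\big]-ir_j\theta\Big\}\,d\theta.$$
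Define $P_C(a)$ symmetrically. Then $P_R(0)$ is the probability that a matrix of independent geometric variables with means $\zeta_{jk}$ has row sums $R$.

Let $\varepsilon=\varepsilon(\delta)>0$ be the small constant fixed in Lemma 5.2. Put
$$\kappa_\ell=\sqrt{\frac{u_\ell}{v_\ell}},\quad \rho_\ell=\sqrt{u_\ell v_\ell}\quad(\ell\text{ short}),\qquad \kappa_\ell=\sqrt{\frac{u_\ell+\varepsilon}{v_\ell+\varepsilon}},\quad \rho_\ell=0\quad(\ell\text{ long}).$$
Let $D_\theta$ be the sequence $\rho_\ell(e^{i\ell\theta}-1)$, and define
$$\chi(z)=\left(\frac1{2\pi}\int_{-\pi}^\pi e^{\Lambda\operatorname{Re}\langle\rho+z,D_\theta\rangle}d\theta\right)^{-1}.$$

**(2.3) Theorem.** *Let $z_\ell$ be independent circular complex Gaussian variables with $\mathbf E|z_\ell|^2=\ell/\Lambda$. Then*
$$\#(R,C)=e^{g(Z)}\,\mathbf E\big[\chi(z)\,P_R(\kappa z)\,P_C(\bar z/\kappa)\big].$$

*Proof.* We have $\mathbf E\exp\{\Lambda\langle \kappa z,V\rangle+\Lambda\langle\bar z/\kappa,U\rangle\}=e^{\Lambda\langle U,V\rangle}$. Write $\tilde z=\rho+z$. By Fubini's theorem the expectation in the statement equals $\int F\,\Theta\,ds\,dt$. Here $\Theta(s,t)$ is the integral of $\chi$ against the complex density
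$$\prod_{\ell\text{ short}}\frac{\Lambda}{\pi\ell}\exp\left\{-\frac\Lambda\ell\Big(\tilde z_\ell-\frac{u_\ell+U_\ell}{\kappa_\ell}\Big)\Big(\bar{\tilde z}_\ell-\kappa_\ell(v_\ell+V_\ell)\Big)\right\},$$
which has total integral 1.

The shift $(s,t)\mapsto(s-\theta,t+\theta)$ of all angles preserves $F$. It moves this density by the rotation $\tilde z_\ell\mapsto e^{i\ell\theta}\tilde z_\ell$. By its definition, $\chi$ has average 1 on every orbit of these rotations. Hence $\Theta$ has average 1 over the shifts, and $\int F\Theta=\int F$. ∎

Gaussian representations of $\#(R,C)$ by power sums are known; see [DG04], [NPS20]. The factor $\chi$ is a smooth form of the Faddeev–Popov device for removing a symmetry.

### (2.4) The plan of the proof

In sparse or oblong cases, $\int|F|$ can be exponentially larger than $\int F$. Theorem 2.3 confines the cancellation to the one-dimensional integrals $P_j$, which we estimate in Section 4. What remains is a Laplace integral with the single large parameter $\Lambda$. We localize it in Section 5 and expand it in Section 6. We never compute the coefficients directly. In Sections 7 and 8 we identify them by repeating every row, or every column, many times. Section 9 is independent of Sections 3–8.

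## 3. Laplace integrals

Let $o=1-1/L$ and $d(x)=2+L|1-x|$. We use the norm
$$\|a\|=\sup_{|x|\le1-1/2L}\frac{|a(x)-a(o)|}{\ln d(x)}.$$

**(3.1) Lemma.** *We have $\|a\|=O(|a|)$. If $w_\ell$ are independent circular complex Gaussian variables with $\mathbf E|w_\ell|^2\le\ell$, then $\mathbf E\|w\|=O(1)$.*

*Proof.* For $|x|\le1-1/4L$,
$$\sum_\ell\frac{|x^\ell-o^\ell|^2}{\ell}=\ln\frac{|1-ox|^2}{(1-|x|^2)(1-o^2)}\le4\ln d(x).$$
This gives the first claim. It also gives $\mathbf E\,e^{|w(x)-w(o)|}=O(d(x)^A)$ for an absolute constant $A$. Therefore the area integral
$$I=L^2\int_{|x|\le1-1/4L}e^{|w(x)-w(o)|}\,d(x)^{-A-3}$$
has $\mathbf EI=O(1)$. The function $e^{|w(x)-w(o)|}$ is subharmonic. Averaging over discs of radius $1/4L$ bounds it by $O(I)\,d(x)^{A+3}$ for $|x|\le1-1/2L$. Thus $\|w\|=O(1+\ln^+I)$. ∎

Let $\mathbb B$ be the real Banach space obtained by completing the finitely supported complex sequences in the norm
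$$\|z\|_{\mathbb B}=\|\kappa z\|+\|z/\kappa\|+\|\kappa'z\|,\qquad\text{where } \kappa'_\ell=\rho_\ell\, o^{-\ell}.$$
All three multipliers are $O(1)$. So $\|z\|_{\mathbb B}=O(|z|)$, and the Gaussian vector of Theorem 2.3 has $\mathbf E\|z\|_{\mathbb B}=O(\Lambda^{-1/2})$.

In the next two lemmas, constants depend only on the parameter $A$.

**(3.2) Lemma.** *Consider bounded continuous functions on $[-\pi L,\pi L]\cup\{|\vartheta|\le1/A\}$, where $L\ge1$, that are holomorphic in the disc and vanish at $0$. Give them the norm $\sup|f(\vartheta)|/\ln(2+|\vartheta|)$. Let $f_0$ be such a function, with $|f_0|\le A$ on the disc, $f_0'(0)=0$, $f_0''(0)$ real, and $\operatorname{Re}f_0\le-\ln(1+\vartheta^2)/A$ on the interval. For $f$ of small norm and large $\lambda$,*
$$\frac1\lambda\ln\left(\sqrt\lambda\int_{-\pi L}^{\pi L}e^{\lambda(f_0+f)}d\vartheta\right)=\phi_0(f)+\frac{\phi_1(f)}\lambda+\frac{\phi_2(f)}{\lambda^2}+O(\lambda^{-3}).$$
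*The $\phi_i$ are bounded, holomorphic in $f$ and independent of $\lambda$. The function $\phi_0$ is the critical value of $f_0+f$ near $0$, and its lowest-order term is $-f'(0)^2/2f_0''(0)$.*

*Proof.* Outside a small fixed interval around $0$, we have $\operatorname{Re}(f_0+f)\le-\Omega(\ln(1+\vartheta^2))$. That part contributes $e^{-\Omega(\lambda)}$, uniformly in $L$. Translate the small interval so that it passes through the unique nearby critical point. The connecting segments contribute $e^{-\Omega(\lambda)}$, and the usual saddle point expansion applies. ∎

The next lemma is a uniform version of Laplace's method on Wiener space; compare [BA88]. For the Cameron–Martin formula, Fernique's theorem and Gaussian integration by parts, see [Bo98].

**(3.3) Lemma.** *Let $w$ be a centered Gaussian vector in a real separable Banach space, with $\mathbf E\|w\|\le A$ and Cameron–Martin product $(\cdot,\cdot)$. Let $\mathcal H$ be the space of bounded holomorphic functions on the complexified ball of radius $1/A$, with the supremum norm. Suppose that $\Phi_0\in\mathcal H$ has norm at most $A$, that $\Phi_0(0)=0$ and $\Phi_0'(0)=0$, and that*
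$$\operatorname{Re}\Phi_0''(0)[h,h]\le(1-1/A)(h,h)\quad\text{for real } h.$$
*Then there are a small $\varepsilon_1>0$, a much smaller $\varepsilon_2>0$, and bounded holomorphic functions $\Psi_0,\Psi_1,\Psi_2$ on $\{\psi\in\mathcal H:\|\psi\|<\varepsilon_2\}$ with the following property. Let $\varsigma$ be the continuous function equal to $1$ on $[0,\varepsilon_1]$, equal to $0$ on $[2\varepsilon_1,\infty)$, and linear in between. For large $\Lambda$ and $z=w/\sqrt\Lambda$,*
$$\mathbf E\big[e^{\Lambda(\Phi_0+\psi)(z)}\varsigma(\|z\|)\big]=\exp\big\{\Lambda\Psi_0(\psi)+\Psi_1(\psi)+\Psi_2(\psi)/\Lambda+O(\Lambda^{-3/2})\big\}.$$
*Moreover, $\Psi_0(\psi)=\psi(0)+O(\|\psi\|^2)$.*

*Proof.* A bounded bilinear form $b$ has trace norm $O(\|b\|)$ on the Cameron–Martin space. Indeed, on finite-dimensional subspaces $\operatorname{tr}(bJ)=\mathbf E\,b(w,Jw)$ for every orthogonal $J$. Hence $\exp\{\frac12\operatorname{Re}\Phi_0''(0)[w,w]\}$ has a bounded moment of some order greater than 1. The inequalities of Hölder and Fernique now give
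$$\mathbf E\exp\Big\{\tfrac12\operatorname{Re}\Phi_0''(0)[w,w]+\|w\|^2/\gamma\Big\}=O(1). \tag{3.3.1}$$

Let $\Phi=\Phi_0+\psi$. The operator $I-\nabla^2\Phi_0(0)$ has real part at least $1/A$, so its inverse is bounded. By contraction, the equation $a=\nabla\Phi(a)$ has a unique small solution in the complexified Cameron–Martin space. It is holomorphic in $\psi$ and has norm $O(\|\psi\|)$. Put $\Psi_0=\Phi(a)-(a,a)/2$ and
$$I(\tau)=\mathbf E\Big[\exp\Big\{\Lambda\Big(\Phi(z+\tau a)-\tau(a,z)-\tfrac{\tau^2}2(a,a)\Big)\Big\}\,\varsigma(\|z\|)\Big],\qquad 0\le\tau\le1.$$
Note that $(a,z)=\Phi'(a)[z]$. So on the support of $\varsigma$ the real part of the exponent is at most
$$\tfrac12\operatorname{Re}\Phi_0''(0)[w,w]+O(\varepsilon_1)\|w\|^2+O(\varepsilon_2)\Lambda .$$
After Gaussian integration by parts, the only term left in $I'(\tau)$ contains the derivative of the cutoff along $a$. It is supported on $\|w\|\ge\varepsilon_1\sqrt\Lambda$. By (3.3.1), $|I(1)-I(0)|\le e^{-\Omega(\varepsilon_1^2)\Lambda}$. This is negligible against $|e^{\Lambda\Psi_0}|$ when $\varepsilon_2$ is much smaller than $\varepsilon_1^2$.

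The exponent in $I(1)$ is
$$\Lambda\Psi_0+\tfrac12\Phi''(a)[w,w]+\tfrac16\Lambda^{-1/2}\Phi'''(a)[w,w,w]+\cdots.$$
Expand in powers of $\Lambda^{-1/2}$. By (3.3.1) the remainder is dominated and the cutoff can be removed from the coefficients. The term of order $\Lambda^{-1/2}$ is odd in $w$ and has expectation zero. The leading coefficient $\det(I-\nabla^2\Phi(a))^{-1/2}$ has modulus $\asymp1$, by (3.3.1) and the trace bound. It has a bounded holomorphic logarithm once $\varepsilon_2$ is small enough. ∎

## 4. The contribution of the rows

The main result of this section is the following theorem. The same statements hold for the columns.

**(4.1) Theorem.**

1. *For $\|a\|\le1/\gamma$ and $Y\ge\gamma$,*
$$P_R(a)=P_R(0)\,e^{\Lambda(\Phi_R(a)+\alpha(a))},\qquad \alpha=\frac{\alpha^{(1)}}Y+\frac{\alpha^{(2)}}{Y^2}+O(Y^{-3}).$$
*The functions $\Phi_R,\alpha^{(1)},\alpha^{(2)}$ are bounded and holomorphic and vanish at $0$. They depend only on $L$, $u$ and the probability measure with mass $x_j/X$ at $x_j$. The function $\alpha$ depends only on these data and $Y$.*

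2. *$\Phi_R$ has no linear term. The real part of its quadratic term is at most the maximum, over real $s$, of the quadratic Taylor polynomial of $\operatorname{Re}\langle u+a,V\rangle$ at $(a,s)=0$.*

3. *For every $0<\eta<1$ and $Y\ge\gamma(\delta,\eta)$ there is a positive measure $\mathfrak m$ on the $s$-torus with $\int e^{-\eta\Lambda\mathcal E(s,0)}d\mathfrak m\le1$ such that, for all $a$,*
$$|P_R(a)|\le P_R(0)\,e^{O(\eta)\Lambda(1+\|a\|)}\int e^{\Lambda\operatorname{Re}\langle u+a,V\rangle}\,d\mathfrak m(s).$$

*Proof.* Fix a row and write $x=x_j$, $r=r_j$ and $\lambda=xY$. Then $r/\lambda=u'(x)$. In the variable $\vartheta=L\theta$, the exponent of $P_j(a)$ is $\lambda(f_0+f)$, where
$$f_0=\frac{u(xe^{i\theta})-u(x)}x-i\theta u'(x),\qquad f=\frac{a(xe^{i\theta})-a(x)}x.$$
We have $|u'|\le2L$ on the disc of radius $1-1/2L$, and $\operatorname{Re}f_0\le-\omega(\theta)/4$. So $f_0$ satisfies the hypotheses of Lemma 3.2.

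The norm of $f$ is $O(\|a\|)$. For $x\ge1/2$ this follows from the definition. For $x<1/2$ we have $L=O(1)$, and it follows from Cauchy's estimate
$$|a_\ell|/\ell=O\big(\|a\|(4/3)^\ell\big). \tag{4.1.1}$$

*Parts (1) and (2).* It suffices to expand $\lambda^{-1}\ln(P_j(a)/P_j(0))$ in powers of $1/Y$, uniformly in $x$, and then average with weights $x_j/X$. When $x$ exceeds a fixed small constant, this is Lemma 3.2.

For smaller $x$, view $P_j(a)$ as a coefficient of a power series and rescale the variable:
$$P_j(a)=e^{-Y(u+a)(x)}\,\frac{(\lambda(1+a_1))^r}{r!}\,T_r(x),$$
where
$$T_r(w)=\frac{r!}{r^r}\,[t^r]\exp\Big\{r\Big(t+\sum_{\ell\ge2}e_\ell w^{\ell-1}t^\ell\Big)\Big\},\qquad e_\ell=\frac{(u_\ell+a_\ell)\,u'(x)^{\ell-1}}{\ell(1+a_1)^\ell}.$$
By (4.1.1), $|e_\ell|\le\gamma^\ell$. Treat the $e_\ell$ as fixed parameters. On a small fixed disc of complex $w$, and for all $r\ge1$,
$$\frac1r\ln T_r(w)=\psi_0(w)+\frac{\psi_1(w)}r+\frac{\psi_2(w)}{r^2}+O(r^{-3}), \tag{4.1.2}$$
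with bounded holomorphic $\psi_i$. For large $r$ this follows from Lemma 3.2 and Stirling's formula. For bounded $r$ it holds because $T_r$ is close to 1.

For $i\ge1$, the coefficient of $w^i$ in $T_r$ is $r^{-i}$ times a polynomial in $r$ divisible by $r$. This property passes to $\ln T_r$. So the coefficient of $w^i$ on the left of (4.1.2) is a Laurent polynomial in $r$ with no power below $r^{-i}$. Consequently $\psi_i$ vanishes at $w=0$ to order at least $i$, and the remainder vanishes to order at least 3.

By Schwarz's lemma, $\psi_i(x)=O(x^i)$ and the remainder at $w=x$ is $O((x/r)^3)$. Since $x/r=1/(Yu'(x))$, this is the required expansion. Its leading term is $\phi_0(f)$, as one sees by letting $r\to\infty$.

The lowest-order term of $\phi_0$ is $-f'(0)^2/2f_0''(0)$. Its real part is at most $\max_{\vartheta\in\mathbb R}\big(\frac12f_0''(0)\vartheta^2+\vartheta\operatorname{Re}f'(0)\big)$. This proves Part (2).

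*Part (3).* Choose $\lambda_0=\lambda_0(\delta,\eta)$ so that, for $\lambda\ge\lambda_0$,
$$L\int_{-\pi}^\pi e^{-\eta\lambda\omega(\theta)}d\theta\le1\quad\text{and}\quad P_j(0)\ge e^{-\eta\lambda}/L .$$
This is possible by (2.2.2) and Lemma 3.2. For such rows, take absolute values in $P_j(a)$ and use the measure $L\,ds_j$.

The other rows have $x\le\lambda_0/Y$ and $r\le2\lambda_0$. By (4.1.1), the series $Y(u+a)(xt)$ equals $\lambda(1+a_1)t$ plus a series whose coefficients have absolute sum at most $\beta=O(\lambda x(1+\|a\|))$. Put $p_r=r^re^{-r}/r!$. For $y\ge0$ we have $y^r/r!\le p_re^y$ and $y^i/i!\le e^y$. Hence
$$\big|[t^r]e^{Y(u+a)(xt)}\big|\le e^{\lambda|1+a_1|}(p_r+e^\beta-1)\le p_r\,e^{\lambda|1+a_1|+\beta/p_r}.$$
Also $P_j(0)\ge e^{-Yu(x)}\lambda^r/r!\ge p_re^{-O(\lambda x)}$. For large $Y$ it follows that
$$|P_j(a)|/P_j(0)\le\exp\big\{\lambda\big(|1+a_1|-\operatorname{Re}(1+a_1)+\eta(1+\|a\|)\big)\big\}.$$
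Up to a factor $e^{O(\eta)\lambda(1+\|a\|)}$, the right side is the modulus of the integrand of $P_j(a)$ at any angle within $\eta$ of $-\arg(1+a_1)$. This arc does not depend on $j$. So we give all these rows one common, uniformly distributed angle, at the cost of a single factor $\pi/\eta\le e^{\eta\Lambda}$. ∎

## 5. The integral away from the origin

In this section we show that only small $z$ matter in Theorem 2.3.

**(5.1) Theorem.** *For $0<\varepsilon_1<1$ and $X,Y\ge\gamma(\delta,\varepsilon_1)$,*
$$\mathbf E\big[\chi(z)\,|P_R(\kappa z)P_C(\bar z/\kappa)|;\ \|z\|_{\mathbb B}\ge\varepsilon_1\big]\le L\,P_R(0)P_C(0)\,e^{-\Omega(\varepsilon_1^2)\Lambda}.$$

Put $\mathcal A(z;s,t)=\operatorname{Re}\big(\langle u+\kappa z,V\rangle+\langle v+\bar z/\kappa,U\rangle\big)$.

**(5.2) Lemma.** *If $\varepsilon$ is small enough, then for each $(s,t)$ there are an angle $\theta$, a number $\Gamma=\Omega(\mathcal E)$ and a sequence $M$ such that $|M|^2,|D_\theta|^2=O(\mathcal E)$ and*
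$$\mathcal A(z;s,t)-\operatorname{Re}\langle\rho+z,D_\theta\rangle=-\Gamma+|z|^2-|z-M|^2\quad\text{whenever } |z|<\infty.$$

*Proof.* The constants in this proof do not depend on $\varepsilon\le1$. Let $W=(\kappa V+\bar U/\kappa)/2$. Since $\operatorname{Re}\langle\rho,D_\theta\rangle=-|D_\theta|^2/2$, the identity holds for every $\theta$ with $\bar M=W-D_\theta/2$ and
$$\Gamma=\Gamma_0+\tfrac14|D_\theta|^2+\operatorname{Re}\langle W-D_\theta,\bar D_\theta\rangle,\qquad \Gamma_0=-\operatorname{Re}\langle u,V\rangle-\operatorname{Re}\langle v,U\rangle-|W|^2 .$$

We have $|V_\ell|^2\le-2v_\ell\operatorname{Re}V_\ell$ and $\kappa_\ell^2v_\ell\le u_\ell+\varepsilon$, and symmetrically for $U$. By (2.2.2), $-\sum_\ell\operatorname{Re}(V_\ell+U_\ell)/\ell=O(\mathcal E)$. Hence $|W|^2=O(\mathcal E)$, and the long indices contribute at least $-O(\varepsilon\mathcal E)$ to $\Gamma_0$.

A short index contributes $(\rho_\ell^2-|\rho_\ell+W_\ell|^2)/\ell$. Here $(\rho_\ell+W_\ell)/\rho_\ell=\mathbf Ee^{i\ell\vartheta}$, where the random angle $\vartheta$ equals $s_j$ with probability $x_j^\ell/2Xv_\ell$ and $-t_k$ with probability $y_k^\ell/2Yu_\ell$. For an independent copy $\vartheta'$,
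$$1-|\mathbf Ee^{i\ell\vartheta}|^2=\mathbf E\big(1-\cos\ell(\vartheta-\vartheta')\big).$$
Keeping only the row–column pairs gives
$$\Gamma_0\ge\tfrac18\mathcal E^*-O(\varepsilon\mathcal E),\qquad\text{where}\quad \mathcal E^*=\sum_{j,k}\frac{x_jy_k}\Lambda\,\omega(s_j+t_k).$$

Let $\theta^*$ minimize $\mathcal E(s-\theta,t+\theta)$. Averaging over $\theta=s_j$ with weights $x_j/X$ shows that the minimum is at most $5\mathcal E^*$. By Cauchy–Schwarz, the short part of $W-D_{\theta^*}$ has squared norm $O(\mathcal E^*)$. Moreover,
$$|D_{\theta^*}|^2\asymp\omega(\theta^*)=O(\mathcal E),\qquad \mathcal E\le10\,\mathcal E^*+4\,\omega(\theta^*).$$

The choice $\theta=0$ gives $\Gamma=\Gamma_0$. The choice $\theta=\theta^*$ gives $\Gamma\ge\Gamma_0+\frac18|D_{\theta^*}|^2-O(\mathcal E^*)$. Take a convex combination with a small fixed weight on the second choice. It shows that the larger of the two values is at least $\Omega(\mathcal E^*+\omega(\theta^*))-O(\varepsilon\mathcal E)$. This is $\Omega(\mathcal E)$ for small $\varepsilon$. ∎

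### (5.3) Proof of Theorem 5.1

Fix $(s,t)$, take $\theta$ from Lemma 5.2, and let $I$ be the arc of radius $1/L\Lambda$ about $\theta$. By Jensen's inequality, $\chi(z)$ is at most $\pi L\Lambda$ times the average of $e^{-\Lambda\operatorname{Re}\langle\rho+z,D_{\theta'}\rangle}$ over $\theta'\in I$.

For such $\theta'$ we have $|D_{\theta'}-D_\theta|=O(1/\Lambda)$. So $M$ changes by $O(1/\Lambda)$ and $\Gamma$ by $O((1+\mathcal E)/\Lambda)$. The Cameron–Martin formula turns the factor $e^{\Lambda(|z|^2-|z-M|^2)}$ into the shift $z\mapsto z+M$. Use $\|z+M\|_{\mathbb B}^2\le2\|z\|_{\mathbb B}^2+O(|M|^2)$ and Fernique's theorem. For a large constant $\gamma$ we obtain
$$\mathbf E\Big[\chi(z)\,e^{\Lambda\mathcal A(z;s,t)+\Lambda\|z\|_{\mathbb B}^2/\gamma}\Big]=O(L\Lambda)\,e^{-\Lambda\mathcal E/\gamma}.$$

Integrate this against the row and column measures of Theorem 4.1(3), with $\eta\le1/\gamma$. The expectation in Theorem 5.1 is then at most
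$$O(L\Lambda)\,P_R(0)P_C(0)\,\sup_{y\ge\varepsilon_1}e^{\Lambda(O(\eta)(1+y)-y^2/\gamma)}.$$
Take $\eta$ much smaller than $\varepsilon_1^2$. ∎

## 6. The integral near the origin

For positive integers $\sigma,\tau$, form new margins by listing each $\tau r_j$ exactly $\sigma$ times and each $\sigma c_k$ exactly $\tau$ times. Let $\#_{\sigma,\tau}$ count the matrices with these margins.

Their typical matrix consists of copies of $Z$. The data $L,u,v,\kappa,\rho,\mathbb B$ and the probability measures in Theorem 4.1(1) do not change, while $X,Y$ become $\sigma X,\tau Y$. The new value of $P_R(0)$ is $p_R(\tau)^\sigma$, and that of $P_C(0)$ is $p_C(\sigma)^\tau$, where $p_R$ and $p_C$ each depend on one argument only.

Let $\alpha_\tau$ be the function $z\mapsto\alpha(\kappa z)$ of Theorem 4.1 for the new margins. Let $\beta_\sigma$ be its column analogue, evaluated at $\bar z/\kappa$. Both extend holomorphically to a fixed ball in the complexification of $\mathbb B$. In the space $\mathcal H$ of bounded holomorphic functions on that ball,
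$$\alpha_\tau=\frac{\alpha^{(1)}}{\tau Y}+\frac{\alpha^{(2)}}{(\tau Y)^2}+O((\tau Y)^{-3}),\qquad \beta_\sigma=\frac{\beta^{(1)}}{\sigma X}+\frac{\beta^{(2)}}{(\sigma X)^2}+O((\sigma X)^{-3}).$$

**(6.1) Theorem.** *Let $X,Y\ge\gamma$. There are bounded holomorphic functions $\Psi_0,\Psi_1,\Psi_2$ on a ball of radius $1/\gamma$ in $\mathcal H$, with $\Psi_0(\psi)=\psi(0)+O(\|\psi\|^2)$, such that for all $\sigma,\tau$,*
$$\begin{aligned}\ln\#_{\sigma,\tau}={}&\sigma\tau g(Z)+\sigma\ln p_R(\tau)+\tau\ln p_C(\sigma)+\ln\big(L\sqrt{\sigma\tau\Lambda}\big)\\&+\operatorname{Re}\sum_{i=0}^2(\sigma\tau\Lambda)^{1-i}\,\Psi_i(\alpha_\tau+\beta_\sigma)+O\big((\sigma\tau\Lambda)^{-3/2}\big).\end{aligned}$$

*Proof.* Write $\Lambda$ for $\sigma\tau\Lambda$. Apply Lemma 3.2 to the integral defining $\chi$, with $f_0=\operatorname{Re}\langle\rho,D_\theta\rangle$ and $f=\operatorname{Re}\langle z,D_\theta\rangle$, both continued holomorphically in $\theta$. The term $\|\kappa'z\|$ of the norm controls $f$. On a fixed complex ball we obtain
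$$\chi=L\sqrt\Lambda\,\exp\big\{\Lambda\Phi_\chi+\chi_1+\chi_2/\Lambda+O(\Lambda^{-2})\big\}.$$
Here $\Phi_\chi,\chi_1,\chi_2$ are bounded, holomorphic and independent of $\sigma,\tau$. For small $z\in\mathbb B$ we have $\Phi_\chi(z)=-\max_\theta\operatorname{Re}\langle\rho+z,D_\theta\rangle$.

Put $\Phi_0(z)=\Phi_R(\kappa z)+\Phi_C(\bar z/\kappa)+\Phi_\chi(z)$. It vanishes to second order at $0$. Since $\Gamma=\Omega(|M|^2)$, Lemma 5.2 gives
$$\mathcal A(z;s,t)+\Phi_\chi(z)\le|z|^2-\Gamma-|z-M|^2\le(1-1/\gamma)|z|^2$$
for small $z$. Scale $(z,s,t)$ to zero and use Theorem 4.1(2). The quadratic term of $\Phi_0$ then has real part at most $(1-1/\gamma)|z|^2$. The squared Cameron–Martin norm for $w=\sqrt\Lambda z$ is $2|\cdot|^2$, so the hypotheses of Lemma 3.3 hold.

Apply that lemma with
$$\psi=\alpha_\tau+\beta_\sigma+\chi_1/\Lambda+\chi_2/\Lambda^2+O(\Lambda^{-3}).$$
Taylor expansion in the last three terms only changes the definitions of $\Psi_1$ and $\Psi_2$. By Theorem 5.1, the part of the expectation removed by the cutoff is exponentially small relative to the main term. Theorem 2.3 completes the proof. ∎

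## 7. Proof of Theorem 1.3

Normalize the multipliers by Lemma 2.1, and write $\alpha=\alpha_1$ and $\beta=\beta_1$. Keep the margins fixed, take $\tau=1$, and let $\sigma\to\infty$.

The ratio $\#_{\sigma,1}/S_R^\sigma$ is the probability that $\sigma$ independent copies of the vector $C'$ of Section 1.2 add up to their mean $\sigma C$. This vector takes every non-negative integer value with sum $N$. The classical local limit theorem therefore gives
$$\#_{\sigma,1}\sim\frac{S_R^\sigma}{\sqrt{(2\pi\sigma)^{n-1}\det\Sigma}},\qquad p_C(\sigma)\sim\prod_k(2\pi\sigma b_k)^{-1/2}.$$
Comparing the linear and constant terms in $\sigma$ with Theorem 6.1, we get
$$\ln S_R=g(Z)+\ln p_R(1)+\Lambda\operatorname{Re}\Psi_0(\alpha),$$
$$\frac12\ln\frac{2\pi b_1\cdots b_n}{\det\Sigma}=\ln\big(L\sqrt\Lambda\big)+\operatorname{Re}\Big(\Lambda\Psi_0'(\alpha)\big[\beta^{(1)}/X\big]+\Psi_1(\alpha)\Big).$$
Symmetrically, $\ln S_C=g(Z)+\ln p_C(1)+\Lambda\operatorname{Re}\Psi_0(\beta)$.

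Define
$$J(\psi)=\Psi_0(\psi+\beta)-\Psi_0(\psi)-\Psi_0'(\psi)\big[\beta^{(1)}/X\big].$$
This function is holomorphic and $O(X^{-2})$ on a fixed ball. We have $J(0)=\Psi_0(\beta)$, because $\Psi_0(0)=0$ and $\Psi_0'(0)[\beta^{(1)}]=\beta^{(1)}(0)=0$. Substituting the three identities into Theorem 6.1 with $\sigma=\tau=1$ gives
$$\theta=\operatorname{Re}\Big(\Lambda\big(J(\alpha)-J(0)\big)+\Psi_1(\alpha+\beta)-\Psi_1(\alpha)\Big)+O(1/\Lambda).$$
By Cauchy's estimates,
$$\theta=O\big(\Lambda X^{-2}Y^{-1}+X^{-1}\big)=O(1/X)=O(r_+/N).\qquad∎$$

## 8. Proof of Theorem 1.5

We first refine the normal approximation for fixed $n$, whose leading term appears in [CM10].

**(8.1) Lemma.** *For fixed $n$ and uniformly in $r$,*
$$\ln\frac{\#(R,C)}G=\varphi(n)+\frac{\Delta_n-3/4}{m}+O_n(m^{-3/2}).$$

*Proof.* The case $n=1$ is trivial. For $n\ge2$, let $d$ be a uniformly random non-negative integer $n$-vector with sum $r$. Then $\#(R,C)/\binom{n+r-1}r^m$ is the probability that $m$ independent copies of $d$ add up to their mean.

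We check that the local Edgeworth expansion [BR76, §22] is uniform in $r$. The vector $d/r$ is bounded, and its covariance, computed below, is uniformly nondegenerate. Given the other coordinates, $d_k$ is uniform on $\{0,\dots,d_k+d_n\}$. Also
$$\mathbf P(d_k+d_n\ge r/n)\ge\frac1n,\qquad \mathbf E\frac1{d_k+d_n+1}=\frac{n-1}{r+n-1}.$$
So on $[-\pi,\pi]^{n-1}$ the characteristic function of $(d_1,\dots,d_{n-1})$ has modulus at most both $1-\Omega_n(\min\{1,r^2|t|^2\})$ and $O_n(1/(r|t|))$. After the substitution $t\mapsto t/r$, these bounds make Fourier inversion uniform.

The moments of $d$ come from
$$\mathbf E\prod_k(1+w_k)^{d_k}=\sum_i\frac{r(r-1)\cdots(r-i+1)}{n(n+1)\cdots(n+i-1)}\,h_i(w).$$
Let $\sum t_k=0$ and $p_i=\sum t_k^i$. Put
$$V=\frac{n\xi}{n+1},\qquad W=\frac{(n+1)(nV-1)}{(n+2)(n+3)}.$$
The second, third and fourth cumulants of $t\cdot d$ are
$$Vp_2,\qquad V\,\frac{n+2r}{n+2}\,p_3,\qquad V(1+6W)p_4+3V(W-V)p_2^2 .$$
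For the standardized cumulant tensors this gives $\sum_ik_{iil}=0$ and
$$\rho_4:=\sum k_{iijj}=\frac{2(n^2-1)(n-6-2/\xi)}{(n+2)(n+3)},\qquad \rho_3:=\sum k_{ijl}^2=\frac{(n^2-1)(n-2)(4+1/\xi)}{(n+2)^2}.$$
The probability in question is therefore
$$\sqrt n\,(2\pi mV)^{-(n-1)/2}\exp\Big\{\frac1m\Big(\frac{\rho_4}8-\frac{\rho_3}{12}\Big)+O_n(m^{-3/2})\Big\}.$$

Stirling's formula gives
$$\binom{k+k\zeta-1}{k\zeta}=\frac{e^{kg(\zeta)}}{\sqrt{2\pi k\xi}}\exp\Big\{-\frac{1+1/\xi}{12k}+O\Big(\frac{(1+1/\xi)^3}{k^3}\Big)\Big\}. \tag{8.1.1}$$
Apply this with $k=m$ and $k=mn$. The constant term of $\ln(\#/G)$ is $\frac{n-1}2\ln(\xi/V)=\varphi(n)$. The coefficient of $1/m$ is
$$\frac{\rho_4}8-\frac{\rho_3}{12}+\frac{n^2-1}{12n}\Big(1+\frac1\xi\Big)=\Delta_n-\frac34.\qquad∎$$

### (8.2) Completion of the proof

Clearly $\Delta_n>0$. Since $\zeta\ge1/n$, we have $1/\xi\le n^2/(n+1)$, and so
$$\Delta_n\le\frac{10n^4+69n^3+153n^2+104n-12}{12n^4+84n^3+192n^2+144n}<\frac56 .$$
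As $\varphi(m)=\frac12-\frac3{4m}+O(m^{-2})$, Lemma 8.1 proves the theorem for bounded $n$. It remains to show that the relative error is $O(n^{-1/2})$ when $m\ge n$ and $n$ is large.

Take $x_j=y_k=\sqrt q$, where $q=\zeta/(1+\zeta)\ge1/2n$, and take $L$ as in the proof of Lemma 2.1. Then (2.1.1) holds with $\delta=1/2$. Also $X\ge Y\ge\sqrt{n/2}$ and $\Delta_n/m\asymp1/\Lambda$.

Let $\mathcal D(\sigma,\tau)$ be $\ln(\#/G)$ for the repeated margins. Note that
$$G=e^{2g(Z)}P_R(0)P_C(0)\Big/\binom{mn+N-1}N.$$
Use Theorem 6.1 and (8.1.1), and add bounded constants to $\Psi_1$ and $\Psi_2$. We get
$$\mathcal D(\sigma,\tau)=\operatorname{Re}\sum_{i=0}^2(\sigma\tau\Lambda)^{1-i}\Psi_i(\alpha_\tau+\beta_\sigma)+O\big((\sigma\tau\Lambda)^{-3/2}\big). \tag{8.2.1}$$

Expand $\Psi_i(\psi+\beta_\sigma)$ in powers of $1/\sigma$ through order $2-i$. Let $J_i(\psi)$ be the remainder at $\sigma=1$. It is holomorphic and $O(X^{i-3})$ on a fixed ball.

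For fixed $\tau$, Lemma 8.1 identifies the terms of orders $\sigma$, $1$ and $1/\sigma$ in (8.2.1). Subtracting them at $\sigma=1$ gives
$$\mathcal D(1,\tau)-\varphi(\tau n)-\frac{\Delta_{\tau n}-3/4}m=\operatorname{Re}\sum_{i=0}^2(\tau\Lambda)^{1-i}J_i(\alpha_\tau)+O\big((\tau\Lambda)^{-3/2}\big). \tag{8.2.2}$$

Now let $\tau\to\infty$. By Lemma 8.1 with rows and columns exchanged, the left side tends to $\varphi(m)-\frac12+\frac3{4m}$. The right side is
$$\operatorname{Re}\Big(\tau\Lambda J_0(0)+\Lambda J_0'(0)\big[\alpha^{(1)}/Y\big]+J_1(0)\Big)+o(1).$$
In particular, $\operatorname{Re}J_0(0)=0$. Subtract this limit from (8.2.2) at $\tau=1$. Cauchy's estimates give
$$\frac\Delta{m+n}-\frac{\Delta_n}m=O\Big(\frac\Lambda{X^3Y^2}+\frac1{X^2Y}+\frac1{\Lambda X}+\frac1{\Lambda^{3/2}}\Big)=O\Big(\frac1{\Lambda Y}\Big).$$
The right side is $O(n^{-1/2})\,\Delta_n/m$, as required. ∎

## 9. Proof of Theorem 1.7

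We use three published inequalities.

* **Brascamp–Lieb** [Ba89]. Suppose that $\sum a_e\otimes a_e=I$ in $\mathbb R^d$, and put $\epsilon_e=|a_e|^2$. For $\psi_e\ge0$,
$$\int\prod_e\psi_e(a_e\cdot w)\,dw\le\prod_e\Big(\int\psi_e(\sqrt{\epsilon_e}\,t)^{1/\epsilon_e}dt\Big)^{\epsilon_e}.$$
Barvinok and Rudelson [BR21] used this for volumes of polytopes. Our point is that here it is asymptotically sharp.
* **Chatterjee** [Ch09, Theorem 2.2]. Let $f$ be a centered polynomial in a standard Gaussian vector, with variance $\mu$. Its total variation distance from $N(0,\mu)$ is at most $2\sqrt5\,\mu^{-1}(\mathbf E|\nabla f|^4)^{1/4}(\mathbf E\|\nabla^2f\|_{\rm op}^4)^{1/4}$.
* **Ginibre** [Gi70]. Consider a density on the torus proportional to $\exp\sum J_{jk\ell}\cos\ell(s_j+t_k)$, with all $J_{jk\ell}\ge0$. Then each $\mathbf E\cos(s_j+t_k)$ is nondecreasing in every coefficient.

Index the cells by $e=(j,k)$ and let $d=m+n-1$. Choose linear coordinates $w$ on $\{t_n=0\}$ in which the Gaussian measure of Section 1.6 is standard. Write $w_e=\sqrt{\xi_e}\,(s_j+t_k)=a_e\cdot w$. Then $\sum a_e\otimes a_e=I$, $|a_e|^2=\epsilon_e$ and $\sum\epsilon_e=d$. The hypotheses therefore force $m\asymp n\to\infty$.

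Let $\mathcal R=Fe^{|w|^2/2}$ where all $|s_j|,|t_k|\le\pi$, and let $\mathcal R=0$ elsewhere. By (2.2.1) and the shift invariance of $F$,
$$\#(R,C)=e^{g(Z)}\det(2\pi Q)^{-1/2}\,\mathbf E\mathcal R .$$

### (9.1) Convergence in probability

The polynomials $f_3$ and $f_4$ are combinations of the $w_e^3$ and $w_e^4$ with bounded coefficients. We have $\nu=\frac18\sum(6+1/\xi_e)\epsilon_e^2=O(1)$.

Both $\mathbf E\sum|w_e|^5$ and $\mathbf E\sum w_e^6$ tend to $0$. Hence $\max|w_e|\to0$ in $L^4$. By Taylor's formula, $\mathcal R=e^{-if_3+f_4+o(1)}$ in probability.

Since $|\sum c_ea_e|^2\le\sum c_e^2$ for real $c_e$, we have
$$|\nabla f_4|^2=O\Big(\sum w_e^6\Big),\qquad |\nabla f_3|^2=O\Big(\sum w_e^4\Big),\qquad \|\nabla^2f_3\|_{\rm op}=O(\max|w_e|).$$
The Poincaré inequality gives $f_4-\nu\to0$ in probability and $\mu=O(1)$. Chatterjee's inequality gives $\mathbf Ee^{-if_3}=e^{-\mu/2}+o(1)$; along subsequences with $\mu\to0$ this is trivial.

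By Scheffé's lemma, it now suffices to prove
$$\mathbf E|\mathcal R|\le e^\nu+o(1). \tag{9.1.1}$$

### (9.2) Localizing the angles

Consider the probability density proportional to $|F|$. It has Ginibre's form with $J_{jk\ell}=(x_jy_k)^\ell/\ell$. In particular, $J_{jk1}\ge2J$, where $J=\delta/(2+2\delta)$.

Compare it with the density proportional to $e^{-JH}$, where $H=\sum(1-\cos(s_j+t_k))$. Its normalizing integral is at least $e^{-O(n\ln n)}$. By Jensen's inequality, $\mathbf EH=O(n\ln n)$ under that density. By symmetry, each term of $H$ has mean $o(1)$.

Let $H_0$ be the part of $H$ in one row or one column. By Ginibre's inequality, $H_0$ has mean $o(n)$ under every density proportional to $|F|e^{\theta H_0}$ with $0\le\theta\le J$. Integrating in $\theta$ gives $\mathbf Ee^{JH_0}=e^{o(n)}$ under the density proportional to $|F|$.

By Markov's inequality and a union bound, the following holds with probability $1-o(1)$. In every row and every column, at least nine tenths of the sums $s_j+t_k$ lie within $1/10$ of $2\pi\mathbb Z$. Any two columns then share a row in which both have this property. Since $t_n=0$, we get $|t_k|\le1/5$ and then $|s_j|\le3/10$ for all $j,k$.

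### (9.3) Proof of (9.1.1)

By Section 9.2, up to a factor $1+o(1)$ we may replace $|F|$ by $\prod\psi_e(w_e)$, where
$$\psi_e(y)=\Big(1+2\xi_e\big(1-\cos(y/\sqrt{\xi_e})\big)\Big)^{-1/2}\,\mathbf 1\{|y|\le\pi\sqrt{\xi_e}\}.$$
We have $\psi_e(y)\le(1+4y^2/\pi^2)^{-1/2}$ everywhere. Near $0$,
$$\ln\psi_e(y)=-\frac{y^2}2+\frac{(6+1/\xi_e)\,y^4}{24}+O(y^6).$$
Therefore
$$\frac1{\sqrt{2\pi}}\int\psi_e(\sqrt{\epsilon_e}\,t)^{1/\epsilon_e}dt=1+\frac{(6+1/\xi_e)\epsilon_e}8+O(\epsilon_e^2).$$
The Brascamp–Lieb inequality gives $\mathbf E|\mathcal R|\le(1+o(1))\exp\{\nu+O(\sum\epsilon_e^3)\}$. This proves (9.1.1) and the theorem. ∎
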